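# The 1/d expansion to all orders for polycubes, lattice trees, lattice animals and percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the growth constants of polycubes, tree polycubes, lattice trees and bond animals on $\mathbb Z^d$ have asymptotic expansions in $1/d$ to all orders, with factorial bounds on the remainders. We prove the same for the site and bond percolation thresholds. This solves a problem of Mejía Miranda and Slade. It also proves the conjecture of Barequet, Barequet and Rote that the polycube growth constant is $(2d-3)e-\frac{31e}{48d}+O(d^{-2})$.

## 1. Introduction

Put $q=2d$ and $s=1/q$. Let $N_n$ count, up to translation, one of the following families in the nearest-neighbour lattice $\mathbb Z^d$:

- *polycubes*: connected sets of $n$ sites;
- *tree polycubes*: sets of $n$ sites that induce a tree;
- *lattice trees*: subtrees with $n-1$ edges;
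- *bond animals*: connected subgraphs with $n-1$ edges.

Lexicographic concatenation gives $N_nN_k\le N_{n+k}$ in each case, as in [Kl]. Hence the growth constant $\lambda_d=\lim_n N_n^{1/n}$ exists and $N_n\le\lambda_d^n$. We write $p_c$ for the threshold of site or bond percolation.

### Earlier results

To my knowledge, the best previous results are the following.

*Polycubes.* Barequet, Barequet and Rote [BBR] proved $\lambda_d=2ed-o(d)$. They conjectured the formula in the abstract, which agrees with the non-rigorous series of Gaunt and Peard [PG, GaP]. Georgakopoulos and Panagiotis [GeP] proved
$$(2d-3)e-O(1/d)\le\lambda_d\le(2d-\tfrac52)e+O(1/\log d).$$
For tree polycubes, $\lambda_d\sim2ed$ was proved in [AB].

*Lattice trees and bond animals.* Mejía Miranda and Slade [MS] obtained three terms. They left open the existence of expansions to all orders and, for trees, the rationality of the coefficients.

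*Percolation.* For site percolation, Heydenreich and Matzke [HM2] obtained three terms. For bond percolation, van der Hofstad and Slade [vHS] obtained an expansion to all orders with rational coefficients, without factorial remainder bounds. Graham [Gra] proved such bounds for the self-avoiding walk.

### New results

**Theorem 1.** Let $F(d)=\log(\lambda_d/2d)$ for any of the four families, or $F(d)=2d\,p_c$ for site or bond percolation. There are numbers $c_0=1,c_1,c_2,\dots$ and a constant $C$ such that, for all $d\ge2$ and $M\ge1$,
$$\Big|F(d)-\sum_{j<M}\frac{c_j}{(2d)^j}\Big|\le\frac{C^M\,M!}{(2d)^M}.\tag{1}$$
The $c_j$ are rational for every model except bond animals.

For bond animals, $c_2$ is irrational by [MS]. We make no claim about Borel summability.

The second theorem shows that one may expand in $1/d$ first and let $n\to\infty$ afterwards.

**Theorem 2.** For each of the four families, $a_n(s)=s^{n-1}N_n$ is a polynomial in $s$, and
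$$c_j=\lim_{n\to\infty}\frac1n\,[s^j]\log a_n(s).\tag{2}$$
Moreover,
$$\lambda_d=(2d-3)e-\frac{31e}{48d}+O(d^{-2})\quad\text{for polycubes},$$
$$\lambda_d=(2d-\tfrac72)e+O(d^{-1})\quad\text{for tree polycubes}.$$

### Method

We build on an idea of Kawamoto and Sakai [KS]. They analyse the one-point function $g_p$ of spread-out trees and animals at a subcritical *base point* $p_1$, defined by $p_1g_{p_1}=1$. They then use the susceptibility at $p_1$ to show that $p_1$ is close to the critical point. As they note, on the nearest-neighbour lattice this choice limits the relative accuracy to $O(d^{-2})$.

We move the base point to where the susceptibility is $e^{cd}$. There a corrected form of their equation holds with exponentially small error. This follows from an inclusion–exclusion expansion whose remainder contains only a *fixed* power of the susceptibility, although its order is proportional to $d$.

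We also use the comparison with Poisson trees of [BCHS], and a count of the coordinate directions used by a configuration, in the spirit of [Gra]. The growth constants need no lace expansion. For percolation we quote the known infrared bounds.

## 2. Decorated trees

A *decoration* of a tree gives each edge a mark in $[0,1]$ and each oriented edge a unit step in $\mathbb Z^d$. Reversing an edge reverses its step. The steps determine the *positions* of the vertices up to translation. In a random decoration, all marks and the steps of distinct edges are independent and uniform. We ignore ties between marks.

A path in a decorated tree is *returning* if it has at least two edges and its ends have equal or adjacent positions. A returning path is

- *closed* if its ends have equal positions;
- a *contact* if all its vertices have distinct positions;
- *tight* if it is closed or a contact.

A tree is *covered* if each edge lies on a returning path, and *tightly covered* if each edge lies on a tight path.

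Let $|T|$ be the number of vertices of $T$. For a function $g$ of rooted decorated trees, put
$$\int g\,dT=\sum_{n\ge1}\frac1{n!}\sum_{T\text{ rooted tree on }\{1,\dots,n\}}\mathbb E\,g(T).$$
Cayley's formula gives $\int_{|T|=n}dT=n^{n-1}/n!\le e^n$ and $\int e^{-|T|}dT=1$.

From now on, a *subtree* $S\subset T$ always contains the root. Let $\partial S$ be the set of edges with exactly one end in $S$. Let $T-S$ be the forest of rooted trees left after deleting the vertices of $S$. The exponential formula gives
$$\int\sum_{S\subset T}h(S)\prod_{T'\in T-S}g(T')\,dT=\int h(S)\exp\Big(|S|\int g\,dT\Big)dS.\tag{3}$$
If one component attached to a specified vertex of $S$ is distinguished and weighted by $g_1$, the right side gains a factor $\int g_1\,dT$.

### Truncated inclusion–exclusion

Let $W$ be a real function of finite edge sets, which we think of as sets of cut edges. For $A$ disjoint from $E(S)$, put
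$$\Delta_SW(A)=\sum_{K\subset E(S)}(-1)^{|K|}W(A\cup K).$$

**Lemma 1.** Let $T$ be a locally finite rooted decorated tree and $m\ge1$. There are sets $A_S\subset\partial S$, determined by $S$, $\partial S$ and their marks, such that
$$W(\varnothing)=\sum_{S\subset T,\ |S|<m}\Delta_SW(\partial S)+\sum_{S\subset T,\ |S|=m}\Delta_SW(A_S).$$

*Proof.* Start with $S$ equal to the root and $A=\varnothing$. While $|S|<m$ and $A\ne\partial S$, take the edge $b\in\partial S\setminus A$ of least mark and substitute
$$\Delta_SW(A)=\Delta_SW(A\cup\{b\})+\Delta_{S+b}W(A).$$
Each subtree $S$ with $|S|\le m$ occurs in exactly one final term. That term is obtained by adding $b$ precisely when $b\in E(S)$. ∎

**Lemma 2.** Suppose $S\subset T$, $|S|=m$, and each edge of $S$ lies on a returning path of $T$ with at most $4m$ edges. Then $T$ has a covered subtree $S'$ with $m\le|S'|\le5m$.

*Proof.* List the edges of $S$ in order of distance from the root. Starting from the root, add their returning paths one at a time. Each union is a covered subtree, each step adds at most $4m$ vertices, and the last union contains $S$. Stop when there are first at least $m$ vertices. ∎

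### The cost of a covered tree

A *local weight* is a function $f$ of finite rooted decorated trees, with steps in $\bigcup_d\mathbb Z^d$, such that:

- $f$ is invariant under permutations of the coordinates;
- $f=1$ on the one-vertex tree, and $|f(S)|\le4^{|S|}$;
- $f(S)=0$ unless $S$ is covered.

Call $f$ *rational* if it vanishes unless $S$ is tightly covered, and its average over the marks is always rational.

**Lemma 3.** For a local weight $f$,
$$\int_{|S|=n}f\,dS=\sum_{0\le j<n}f_{n,j}s^j,$$
with $f_{n,j}$ independent of $d$. Put $\Psi_j(y)=\sum_nf_{n,j}y^n$. Then $\Psi_0(y)=y$, and for each $r\ge1$ there is $C_r$ such that
$$\sum_n|f_{n,j}|r^n\le(C_rj)^j\qquad(j\ge1).\tag{4}$$
If $f$ is rational, then $\Psi_j\in\mathbb Q[y]$.

*Proof.* Fix a rooted tree with $k=n-1\ge1$ edges. A decoration partitions the edges into classes of parallel edges. If there are $k-i$ classes, call $i$ the *defect*. A given partition of defect $i$ has probability
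$$\frac{d(d-1)\cdots(d-k+i+1)}{d^k}=(2s)^i\prod_{0\le l<k-i}(1-2ls).$$
The conditional mean of $f$ given the partition does not depend on $d$. This proves the first assertion.

A partition of defect $i$ is the component structure of a graph with $i$ edges on $k$ points. So there are at most $(k^2/2)^i/i!$ such partitions. The product above is dominated coefficientwise by $e^{k^2s}$. Using $k^{2j}\le(2j)!\,e^k$, we get
$$\big|[s^j]\,\mathbb Ef\big|\le4^n\frac{(2k^2)^j}{j!}\le(4e)^n(4j)^j.\tag{5}$$

Only covered decorations of defect $i\le j$ contribute to this coefficient. Call an edge *repeated* if another edge is parallel to it, and let $U$ be the set of ends of repeated edges. There are at most $2i$ repeated edges, so $|U|\le4j$. A returning path has at least two edges, of which at most one is not repeated. Hence $U$ meets every edge. In particular $j\ge1$, so $\Psi_0(y)=y$.

Every vertex with a child is in $U$ or is the parent of a vertex of $U$. Thus a contributing tree $S$ has $\pi(S)\le8j$, where $\pi(S)$ counts the vertices with a child.

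Put $\beta=4er$. Let $G_h$ be the integral of $\beta^{|S|-1}e^{-2\beta\pi(S)}$ over trees of height at most $h$. Then $G_0=1$ and $G_{h+1}=1+e^{-2\beta}(e^{\beta G_h}-1)$, so $G_h\le2$ for all $h$. Therefore
$$\int_{\pi(S)\le8j}\beta^{|S|}dS\le2\beta e^{16\beta j}.$$
With (5), this gives (4).

Finally, suppose $S$ is tightly covered. Every edge of a closed path is repeated. Both end edges of a contact are repeated, since otherwise deleting one would leave a closed path. So a non-repeated edge lies between two repeated edges, and $U$ contains every vertex. Hence $|S|\le4j$, which proves the last assertion. ∎

### Parameters

Fix a small $\varepsilon>0$, let $d$ be large, and put
$$m=2\lfloor\varepsilon d\rfloor,\qquad\eta=2^{-m},\qquad B=\eta^{-1/5},$$
$$\theta=\int_{m\le|S|\le5m}\mathbf 1\{S\text{ covered}\}\,dS+(q+1)(m/q)^{m/2}.$$
In bounds of the form $C^m$, the constant $C$ may change from line to line but does not depend on $\varepsilon$ or $d$.

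Apply (4) to $f=\mathbf 1\{\text{covered}\}$. Since $ms\le\varepsilon$, the integral in $\theta$ is at most $r^{-m}\sum_{j\ge1}(5C_r\varepsilon)^j$. Here $r$ is arbitrary. So for any given $C$, if $\varepsilon$ is small enough and $d$ is large,
$$C^m\theta\le C^m\theta^{1/2}\le\eta.\tag{6}$$

Let $D$ be the step distribution of simple random walk. Since $m$ is even, $D^{*m}$ is largest at $0$. The steps of a closed walk can be matched in opposite pairs, so
$$\max_xD^{*m}(x)\le(m-1)!!\,q^{-m/2}\le\theta/(q+1).\tag{7}$$

For a local weight $f$, define
$$\Psi_{<m}(y)=\int_{|S|<m}y^{|S|}f(S)\,dS,\qquad\Phi_M(y,\sigma)=\sum_{j<M}\Psi_j(y)\sigma^j.$$
For $|y|\le3$ and small $\varepsilon$, (4) with $r=6$ gives
$$|\Psi_{<m}(y)-\Phi_m(y,s)|\le\sum_{1\le j<m}s^j\sum_{n\ge m}|f_{n,j}|3^n\le\eta.\tag{8}$$

### Reduction to an exponential estimate

By (4) there is $\rho\in(0,\frac12)$ such that $|\Phi_M(y,\sigma)-y|\le0.01$ for all $M$, $|y|\le3$ and $|\sigma|\le\rho/M$. Writing primes for $y$-derivatives, Cauchy's estimate gives
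$$|\Phi_M'-1|\le0.01,\qquad|\Phi_M''|\le0.02\qquad(|y|\le2).\tag{9}$$
By Rouché's theorem, each of the following equations has a unique root $y_M(\sigma)$ in $|y-1|<\frac12$. The root is analytic in $\sigma$, and real for real $\sigma$. We use it to define $F_M$:
$$\text{growth constants:}\qquad y\,\Phi_M'(y,\sigma)=1,\qquad F_M(\sigma)=\Phi_M(y_M,\sigma)-\log y_M;$$
$$\text{percolation:}\qquad\Phi_M(y,\sigma)=1,\qquad F_M(\sigma)=(1-e^{-\sigma y_M})/\sigma.$$
In both cases $F_M$ is analytic with $|F_M|\le3$ on $|\sigma|\le\rho/M$, and $F_M(0)=1$.

For $j<M$, put $c_j=[\sigma^j]F_M$. By implicit differentiation at $(y,\sigma)=(1,0)$, this does not depend on $M$. It is a polynomial over $\mathbb Q$ in the values and derivatives of $\Psi_1,\dots,\Psi_j$ at $1$. So $c_j\in\mathbb Q$ if $f$ is rational.

**Lemma 4.** Suppose that $\varepsilon$ is small enough and that, for some $c>0$ and all large $d$,
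$$|F(d)-F_m(s)|\le e^{-cd}.\tag{10}$$
Then (1) holds.

*Proof.* Cauchy's estimate for $F_{j+1}$ gives $|c_j|\le(C_*j)^j$ for $j\ge1$, with $C_*$ independent of $\varepsilon$. If $\varepsilon\le\rho/2$, Cauchy's estimate for $F_m$ gives $|F_m(s)-\sum_{j<m}c_js^j|\le6\eta$.

For large $d$ and $M\le m$, the left side of (1) is therefore at most
$$e^{-cd}+6\eta+\sum_{M\le j<m}(C_*js)^j.$$
Consecutive terms of the sum have ratio at most $eC_*\varepsilon\le\frac12$. Now (1) follows from $e^{-t}\le M!\,t^{-M}$ and $M^M\le e^MM!$.

In the remaining cases, $Ms$ is bounded below by a positive constant. Since $F$ is bounded, $|F(d)|$ and each $|c_j|s^j$ with $j<M$ are at most $(C'Ms)^M$ for a suitable $C'$. So (1) holds again. ∎

## 3. Growth constants

### A common representation

**Lemma 5.** For each of the four families there is a function $V$ from decorated paths to $[0,1]$, supported on returning paths and invariant under permutations of the coordinates, such that
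$$w(T)=\prod_{P\text{ path in }T}(1-V(P))\qquad\text{satisfies}\qquad\int_{|T|=n}w\,dT=na_n.$$

*Proof.* For the first three families, let $V=1$ on closed paths and $V=0$ on paths that are not tight. On a contact $P$, put
$$V(P)=\begin{cases}0&\text{for lattice trees},\\1&\text{for tree polycubes},\\\text{the largest mark on }P&\text{for polycubes}.\end{cases}$$
The claim is immediate for lattice trees and tree polycubes.

For a polycube, give independent uniform marks to all lattice edges between its sites. A spanning tree $T$ is the minimal one exactly when each other edge has a larger mark than every edge on the contact joining its ends. Given the marks on $T$, this has probability $w(T)$. So the averages of $w(T)$ over the marks sum to $1$ over all spanning trees, which proves the claim. (This is a case of the tree formula of [BrK].)

For bond animals, orient each lattice edge in the positive coordinate direction. Each edge of a decorated tree then has a head. For a closed path $Q$, let $h(Q)$ be the head of its edge of largest mark. Call a decorated tree *admissible* if

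1. distinct edges occupy distinct lattice edges, and
2. $h(Q)$ is a leaf (a vertex of degree one) for every closed path $Q$.

Let $V(P)=1$ if $P$ is returning and, viewed as a tree, is not admissible. Otherwise let $V(P)=0$.

Admissibility passes to connected subgraphs. A failure of condition 1 is witnessed by the shortest path containing both edges. A failure of condition 2 is witnessed by $Q$, or by $Q$ extended by one edge at $h(Q)$. These paths are returning, so $w$ is the indicator of admissibility.

Given a bond animal with distinct marks, take its minimal spanning tree. Detach every other edge from its head, and give it a new leaf as head. Each detached edge has the largest mark on its fundamental cycle. A closed path in the resulting tree either traces one such cycle, or joins two new leaves and lies within their two cycles. So the tree is admissible.

Conversely, let $T$ be admissible, and call the vertices $h(Q)$ *ghosts*. Of two vertices at the same position, at least one is a ghost. Each occupied position also carries a non-ghost: a non-leaf if there is one, and otherwise the leaf whose edge has the least mark. Deleting the ghosts therefore leaves a spanning tree of the image of $T$. Every other edge has a ghost as its head. The path from that ghost to the non-ghost at the same position shows that the edge has the largest mark on its fundamental cycle. So the spanning tree is minimal, and $T$ arises from its image by the construction above.

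This is a bijection between marked animals, up to translation, and admissible trees, up to isomorphism. It preserves the marks, and the claim follows. ∎

For a forest, let $w$ be the product over its components. On a finite tree $T$, put $W(K)=w(T\setminus K)$. Cutting edges can only increase $W$. An edge on no returning path has no effect on $W$. Hence
$$f(S)=\sum_{K\subset E(S)}(-1)^{|K|}w(S\setminus K)$$
is a local weight. It is rational for the first three families, where $V$ is supported on tight paths.

### Generating functions

Write $\dot G=z\,dG/dz$, and define
$$R(z)=\sum_nna_nz^n,\qquad\chi=\dot R,\qquad X=1+\chi,\qquad Y=ze^R.$$
The radius of convergence of $R$ is $z_c=q/\lambda_d$, so $F(d)=-\log z_c$. For lattice trees, $R(p)$ is the quantity $pg_p$ of [KS].

Write $G\preceq H$ if $|[z^n]G|\le[z^n]H$ for all $n$. Then
$$\dot Y=YX,\qquad R\preceq Y,\qquad\dot X\preceq RX^3.\tag{11}$$
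For the second relation, cut all edges at the root. For the third, note that $\dot X=\sum n^3a_nz^n$ counts trees with three marked vertices. At their median, cut off each branch that contains a marked vertex.

We need two further facts. First, $N_n\le\lambda_d^n$ gives $a_nz_c^n\le q$, so
$$\chi(z)\le2q\,(1-z/z_c)^{-3}\qquad(0<z<z_c).\tag{12}$$

Second, $X(z)\to\infty$ as $z\uparrow z_c$. Indeed, (11) gives $\dot X\preceq X^4$, so every Taylor polynomial $X_k$ of $X$ satisfies $\dot X_k\le X_k^4$ for $z>0$. Hence $X_k(z)^{-3}\ge X_k(z_c)^{-3}-3\log(z/z_c)$ for $z>z_c$. If $X(z_c)$ were finite, the series would converge beyond $z_c$.

The next proposition is the main estimate. Its power of $X$ does not grow with $m$.

**Proposition 6.** We have $R=\Psi_{<m}(Y)+\mathcal E$, where
$$\mathcal E\preceq C^m\theta\,X^2\sum_{n\le6m}Y^n.$$

*Proof.* Multiply the identity of Lemma 1 by $z^{|T|}$ and integrate. Since $\Delta_SW(\partial S)=f(S)\,w(T-S)$, formula (3) turns the first sum into $\Psi_{<m}(Y)$.

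In the second sum, monotonicity gives $|\Delta_SW(A_S)|\le2^mw(T-S)$. A term vanishes unless every edge of $S$ lies on a returning path of $T$. We split the remaining pairs $(T,S)$ into two cases.

*Case 1: all these paths can be chosen with at most $4m$ edges.* Take $S'$ from Lemma 2 and put $H=S\cup S'$. Then $|H|\le6m$ and $w(T-S)\le w(T-H)$. Given $H$, there are at most $2^{6m}$ choices of $S$. By (3), the contribution is dominated by
$$2^{7m}\sum_{n\le6m}\alpha_nY^n,\qquad\alpha_n=\int_{|H|=n}\#\{S'\subset H\text{ covered}:m\le|S'|\le5m\}\,dH.$$
Formula (3) with $g(T)=e^{-|T|}$ gives $\sum_n\alpha_ne^{-n}\le\theta$. So $\alpha_n\le e^{6m}\theta$ for $n\le6m$.

*Case 2: some returning path $P$ with more than $4m$ edges contains an edge of $S$.* Then $P\cap S$ is a path with ends $u,v$, which can be chosen in at most $m^2$ ways. The rest of $P$ consists of two legs outside $S$, one of which may be empty. One leg, say $u=u_0,u_1,\dots,u_\ell$, has $\ell\ge m$.

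Cut the first $m$ edges of this leg, which can only increase the weight. Their steps no longer occur in the weight. By (7), given all other decorations, $P$ is returning with probability at most $\theta$.

Now sum over the pieces. The trees at $u_1,\dots,u_{m-1}$ give $R^{m-1}$. The tree containing $u_m$ and $u_\ell$ gives $\chi$. The other leg gives $1+\chi$. The tree $S$ with its remaining branches gives at most $e^mY^m$. The contribution is therefore dominated by
$$2^mm^2e^m\theta\,Y^mR^{m-1}\chi X\preceq C^m\theta\,Y^{2m-1}X^2.\qquad∎$$

### The base point

Write $\Phi=\Phi_m(\cdot,s)$. Suppose $0<z<z_c$ and $y=Y(z)\le2$. A coefficientwise bound can be differentiated, so Proposition 6, (11) and (6) give
$$|\mathcal E|+|\dot{\mathcal E}|\le\eta X^4.$$
We have $\log z=\log y-R$. Differentiating the identity in Proposition 6 gives $X-1=y\Psi_{<m}'(y)X+\dot{\mathcal E}$. Using (8), and Cauchy's estimate for its derivative, we obtain
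$$|\log z-\log y+\Phi(y)|\le2\eta X^4,\qquad\Big|1-y\Phi'(y)-\frac1X\Big|\le3\eta X^3.\tag{13}$$

Let the base point $z_1$ be the least $z>0$ at which $X=B$ or $Y=2$. Since $X$ diverges, $z_1<z_c$. At $z_1$, (13) gives $y\Phi'(y)\le1+3B^{-2}$, whereas $2\Phi'(2)\ge1.98$. So $y\ne2$, and $X(z_1)=B$.

Now (13) gives $|1-y\Phi'(y)|\le4/B$. By (9), the function $y\Phi'(y)$ has derivative at least $\frac12$ on $[0,2]$. Hence $|y-y_m(s)|\le8/B$. The first inequality in (13) then yields
$$-\log z_1=F_m(s)+O(1/B).$$
Finally, (12) gives
$$0<1-z_1/z_c\le\big(2q/(B-1)\big)^{1/3}.$$
Since $B$ grows exponentially in $d$, (10) holds. By Lemma 4, this proves Theorem 1 for the four growth constants. ∎

## 4. Proof of Theorem 2

**Interchange of limits.** Lemma 1 has no remainder when the cutoff exceeds $|T|$. So $R=\Psi(Y)$ as formal power series, where $\Psi=\sum_js^j\Psi_j$. Since $Y=ze^{\Psi(Y)}$, Lagrange inversion gives
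$$a_n(s)=n^{-2}[y^n]e^{n\Psi(y)}.$$
This is a polynomial in $s$. Fix $M>j$. Modulo $\sigma^M$, the polynomial $a_n(\sigma)$ agrees with
$$\tilde a_n(\sigma)=n^{-2}[y^n]e^{n\Phi_M(y,\sigma)}=\frac{e^{nF_M(\sigma)}}{2\pi n^2}\int_{-\pi}^{\pi}e^{nh_\sigma(t)}dt,$$
where $h_\sigma(t)=\Phi_M(y_Me^{it},\sigma)-\Phi_M(y_M,\sigma)-it$.

We have $h_\sigma(0)=h_\sigma'(0)=0$, and $h_\sigma(t)\to e^{it}-1-it$ in $C^3[-\pi,\pi]$ as $\sigma\to0$. So $\operatorname{Re}h_\sigma(t)\le-t^2/10$ for $\sigma$ in a small complex disc. By Laplace's method, $\sqrt n$ times the integral converges uniformly on that disc to $(-2\pi/h_\sigma''(0))^{1/2}\ne0$.

Thus $n^{-1}\log\tilde a_n\to F_M$ uniformly on the disc. The Taylor coefficients converge too, which proves (2).

**The first coefficient.** The definition of $F_M$ gives $c_1=\Psi_1(1)$. For the first three families, $\Psi_1$ comes from tightly covered trees of defect one. By the proof of Lemma 3, the two repeated edges of such a tree contain all its vertices. There are only two possibilities:

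- a path with steps $\xi,-\xi$, which has probability $s$ and $f=-1$;
- a path with steps $\xi,\zeta,-\xi$ and $\zeta\perp\xi$, which has probability $s(1-2s)$ and $f=-V$.

Rooted paths on $n\ge2$ vertices have total mass $n/2$. Hence
$$\Psi_1(y)=-\tfrac32y^3-2\kappa y^4,$$
where $\kappa$ is the mean of $V$ on a three-edge contact. For lattice trees, polycubes and tree polycubes we have $\kappa=0,\frac34,1$, so $c_1=-\frac32,-3,-\frac72$ respectively. The first value agrees with [MS]. The last proves the claim for tree polycubes.

**The second coefficient for polycubes.** Let $\mathrm{DX}(n,k)$ count the $n$-site polycubes in $\mathbb Z^k$ that use all $k$ directions. Then $N_n=\sum_k\binom dk\mathrm{DX}(n,k)$. The following formulas are proved in [BBR] and [ABBR]:
$$\mathrm{DX}(n,n-1)=2^{n-1}n^{n-3},$$
$$\mathrm{DX}(n,n-2)=2^{n-3}n^{n-5}(n-2)(2n^2-6n+9),$$
$$\mathrm{DX}(n,n-3)=\tfrac13\,2^{n-6}n^{n-7}(n-3)(12n^5-104n^4+360n^3-679n^2+1122n-1560).$$
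For fixed $n$ they give
$$\frac{a_n(s)}{a_n(0)}=\Big(1+\frac{u_1s}{1-2(n-2)s}+u_2s^2+O(s^3)\Big)\prod_{l=1}^{n-2}(1-2ls),$$
where
$$u_1=n^2-6n+\tfrac{31}2-\tfrac{39}{2n}+\tfrac9{n^2},\qquad u_2=\tfrac12n^4-\tfrac{22}3n^3+\tfrac{93}2n^2-\tfrac{4055}{24}n+O(1).$$
Therefore
$$[s^2]\log a_n(s)=u_2-\tfrac12u_1^2+2(n-2)u_1-2\sum_{l=1}^{n-2}l^2=-\tfrac{139}{24}n+O(1).$$
By (2), $c_2=-\frac{139}{24}$. Theorem 1 now gives
$$\lambda_d=2de\,\exp\Big(-3s-\tfrac{139}{24}s^2+O(s^3)\Big)=(2d-3)e-\frac{31e}{48d}+O(d^{-2}).\qquad∎$$

## 5. Percolation

In site percolation, call a path *open* if all its sites except possibly the first are open. In both models, let $\mathcal C$ be the set of sites reached by open paths from $0$. Put $\tau(x)=\mathbb P_p(x\in\mathcal C)$ and, in this section, $\chi=\mathbb E_p|\mathcal C|$.

We use Russo's formula, the BK inequality, and the following known facts.

**(P1)** The function $\chi$ is finite and continuous on $[0,p_c)$ and diverges at $p_c$ [AN, Gri]. The tree-graph inequality [AN] gives $\sum_u\mathbb P_p(u,u+x\in\mathcal C)\le\chi\,\tau^{*2}(x)$, and so $\mathbb E_p|\mathcal C|^2\le\chi^3$.

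**(P2)** $qp_c\to1$ as $d\to\infty$ [Ke].

**(P3)** The Fourier transforms satisfy $|\hat\tau(k)|\le C/(1-\hat D(k))$, uniformly in $p<p_c$ and large $d$. See [HS, HH] for bonds, and [HM1, Theorem 1.1] for sites, where our $\hat\tau$ is their $1+p\hat\tau_p$. Together with the random-walk integrals of [HH, Proposition 5.5], this shows that
$$t_l:=(D^{*l}*\tau^{*3})(0)\qquad\text{satisfies}\qquad t_2=O(q^{-1}),\quad t_4=O(q^{-2}).$$

Define $\mu$ by $p=1-e^{-\mu s}$. By (P2), $qp\le\mu\le2$ for large $d$ and $p<p_c$.

### Large susceptibility implies near-criticality

The next lemma is the argument of [AN]. We include it to make the uniformity in $d$ explicit.

**Lemma 7.** For large $d$, if $2\le\chi(p)<\infty$, then $p_c-p\le1/\chi(p)$.

*Proof.* Put $\tau_+=\tau-\mathbf 1_0$. Then $\tau_+\le2D*\tau$, so $\tau^{*3}\le\mathbf 1_0+6D*\tau^{*3}$. For odd $l$ we have $D^{*l}(0)=0$, and hence $t_l\le6t_{l+1}$. Thus $t_1=O(q^{-1})$ and $t_3=O(q^{-2})$.

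We count closed pivotal edges or sites, conditionally on $\mathcal C$. Below, $\chi'$ is the lower right derivative.

For bonds, let $v$ be a neighbour of $u\in\mathcal C$. By BK, the expected number of sites reached from $v$ while avoiding $\mathcal C$ is at least $\chi-\chi\sum_{x\in\mathcal C}\tau(x-v)$. Russo's formula and (P1) give
$$(1-p)\chi'\ge q\chi^2(1-t_1).$$

For sites, let $\partial\mathcal C$ be the outer vertex boundary, so that $\mathbb E_p|\partial\mathcal C|=\frac{1-p}p(\chi-1)$. From $v\in\partial\mathcal C$, the expected number of sites reached without re-entering $\mathcal C\cup\partial\mathcal C$ is at least $\chi-\chi\sum_{x\in\mathcal C\cup\partial\mathcal C}\tau_+(x-v)$. By (P1),
$$\mathbb E_p\sum_{v\in\partial\mathcal C}\ \sum_{x\in\mathcal C\cup\partial\mathcal C}\tau_+(x-v)\le\chi\,\big(\tau^{*2}*qD*(\mathbf 1_0+qD)*\tau_+\big)(0)\le\chi\,(2qt_2+2q^2t_3).$$
The right side is $O(\chi)$, so
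$$(1-p)\chi'\ge\tfrac{1-p}p\,\chi(\chi-1)-O(\chi^2).$$

In both models, $\chi'\ge\chi^2$ when $\chi\ge2$ and $d$ is large. Integrate up to $p_c$. ∎

### Percolation as a pruned tree

Let $\mathcal T$ be a randomly decorated Galton–Watson tree with Poisson($\mu$) offspring and root at position $0$. Order its vertices by generation, and within a generation by the mark of the parent edge.

We *prune* a rooted tree in this order. The root survives. Another vertex $v$ survives if its parent survives and no earlier survivor $u$ blocks it. In both models, $u$ *blocks* $v$ if they have the same position. In the site model, $u$ also blocks $v$ if their positions are adjacent and $u$ precedes the parent of $v$.

For a finite edge set $K$, prune each component of $\mathcal T\setminus K$ separately. Let $W(K)$ be the number of vertices $v$ such that $v$ and all its ancestors in $\mathcal T$ survive in their own components.

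**Lemma 8.** Condition on generations $0,\dots,g$, and let $K$ be a set of edges within these generations. The components of $\mathcal T\setminus K$ are conditionally independent. Each can be coupled with percolation of parameter $p$ so that every survivor of generation $g+\ell$ is joined to its generation-$g$ ancestor by an open self-avoiding path of $\ell$ steps. For $g=0$, the survivors occupy exactly $\mathcal C$.

*Proof.* Independence is the branching property. Work in one component. Consider a survivor $u$ of generation $h\ge g$ at position $x$, and a neighbour $x'$ of $x$ that carries no survivor of generation at most $h$.

In the bond model, $u$ *tests* the edge $xx'$. In the site model, $u$ tests the site $x'$, provided no earlier survivor is adjacent to $x'$. The test succeeds if $u$ has a child at $x'$. This has probability $1-e^{-\mu s}=p$, independently of all previous tests. Nothing is tested twice.

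A survivor appears at $x'$ in generation $h+1$ exactly when such a test succeeds, and its parent has then made a successful test. Declare tested edges or sites open or closed according to the outcome, and sample all others independently. When $g=0$, every edge or site on the boundary of the occupied set has been tested and is closed. ∎

In particular, $\mathbb EW(\varnothing)=\chi$. For $p<p_c$, all $W(K)$ are almost surely finite.

**Lemma 9.** On any locally finite rooted decorated tree, suppose $W(K)\ne W(K\cup\{b\})$. Then $b$ lies on a tight path whose ends both survive when $K\cup\{b\}$ is cut.

*Proof.* Compare the two prunings. The end of $b$ nearer the root has the same status in both. If it dies, its descendants are not counted and block no other vertex, so the two values of $W$ agree. Hence it survives.

Let $v$ be the first vertex whose status differs. Then $v$ survives when $b$ is cut, and otherwise is blocked by a survivor $u$ on the other side of $b$. The vertex $u$ is neither the parent nor a child of $v$. So the path from $u$ to $v$ is returning, and it contains $b$. All its vertices survive when $b$ is cut.

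If their positions are distinct, this path is a contact. Otherwise two of them share a position. These two lie on opposite sides of $b$, because survivors in one component have distinct positions. The closed path between them has the required properties. ∎

For a finite tree $S$, let $f(S)=\Delta_SW(\varnothing)$, with $W$ computed on $S$ alone. Then $|f(S)|\le|S|2^{|S|-1}$, and $f$ depends on the marks only through their order. By Lemma 9, $f$ is a rational local weight.

**Proposition 10.** For large $d$ and $0<p<p_c$,
$$1-\Psi_{<m}(\mu)=\frac{1+\mu\mathcal E}{1+\mu\chi},\qquad\text{where }|\mathcal E|\le\eta\,\chi^{5/2}.$$

*Proof.* Take expectations in Lemma 1. By the Mecke formula for Poisson processes, subtrees $S\subset\mathcal T$ have intensity $\mu^{|S|-1}dS$. Given $S$, each of its vertices carries an independent Poisson($\mu$) number of further Galton–Watson trees.

Suppose $\partial S\cup K$ is cut, with $K\subset E(S)$. Each counted vertex of $S$ contributes itself and, on average, $\mu\chi$ survivors in these further trees. Therefore
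$$\mu\chi=\Psi_{<m}(\mu)(1+\mu\chi)+\mu\mathcal E,\qquad\mathcal E=\mathbb E\sum_{|S|=m}\Delta_SW(A_S).$$
This rearranges to the stated identity. It remains to bound $\mathcal E$.

Let $\mathcal F$ be the $\sigma$-field of generations $0,\dots,m$. Let $Z$ be the number of subtrees with at most $m+1$ vertices. These generations contain at most $Z$ vertices. The union of four such subtrees has $n\le4m+1$ vertices, and it arises from at most $2^{4n}$ quadruples. Hence
$$\mathbb EZ^4\le\sum_{n\le4m+1}2^{4n}(2e)^n\le C^m.$$

Let $\mathcal K$ be the list of sets $A_S\cup K$ with $|S|=m$ and $K\subset E(S)$. It is $\mathcal F$-measurable and has length at most $2^mZ$. For $K\in\mathcal K$, Lemma 8 bounds $W(K)$ by a sum of at most $Z$ cluster sizes. So (P1) gives $\mathbb E[W(K)^2\mid\mathcal F]\le Z^2\chi^3$.

Let $\mathcal B$ be the event that $\Delta_SW(A_S)\ne0$ for some $S$ with $|S|=m$. By Cauchy–Schwarz,
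$$|\mathcal E|\le\mathbb E\Big[\mathbf 1_{\mathcal B}\sum_{K\in\mathcal K}W(K)\Big]\le C^m\chi^{3/2}\,\mathbb P(\mathcal B)^{1/2}.\tag{14}$$

Suppose $\mathcal B$ occurs, and take such an $S$. By Lemma 9, each edge of $S$ lies on a returning path whose ends survive in different components for some $K\in\mathcal K$.

If all these paths have at most $4m$ edges, Lemma 2 gives a covered subtree with between $m$ and $5m$ vertices. The expected number of such subtrees is at most $2^{5m}\theta$.

Otherwise, for some $K\in\mathcal K$, a survivor of generation at least $2m$ is within lattice distance one of a survivor of another component. Fix $K$ and condition on $\mathcal F$. By BK and (7), two given sites are joined by an open self-avoiding path of at least $m$ steps with probability at most
$$(qp)^m\max_x(D^{*m}*\tau)(x)\le2^m\theta\chi/(q+1).$$
The expected total number of survivors is at most $Z\chi$, and different components are independent. By Lemma 8, the expected number of such pairs of survivors is therefore at most $Z^2\,2^m\theta\chi^2$.

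Summing over $\mathcal K$ gives
$$\mathbb P(\mathcal B)\le2^{5m}\theta+4^m\,\mathbb E[Z^3]\,\theta\chi^2\le C^m\theta\chi^2.$$
Now (14) and (6) complete the proof. ∎

### The base point

By (P1), there is $p_1<p_c$ with $\chi(p_1)=B$. Let $\mu_1$ be the corresponding value of $\mu$. Since $\chi\le1/(1-qp)$ when $qp<1$, we have $\frac12\le\mu_1\le2$.

At $p_1$, Proposition 10 gives $|\mathcal E|\le1$. With (8), it follows that $\Phi_m(\mu_1,s)=1+O(1/B)$. By (9), $\mu_1=y_m(s)+O(1/B)$. Hence
$$qp_1=\frac{1-e^{-s\mu_1}}s=F_m(s)+O(1/B).$$
Lemma 7 gives $0<q(p_c-p_1)\le q/B$. So (10) holds, and Lemma 4 completes the proof of Theorem 1. ∎

## References

[AB] G. Aleksandrowicz, G. Barequet, The growth rate of high-dimensional tree polycubes, *European J. Combin.* 35 (2014).

[ABBR] A. Asinowski, G. Barequet, R. Barequet, G. Rote, Proper $n$-cell polycubes in $n-3$ dimensions, *J. Integer Seq.* 15 (2012), Article 12.8.4.

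[AN] M. Aizenman, C. M. Newman, Tree graph inequalities and critical behavior in percolation models, *J. Stat. Phys.* 36 (1984).

[BBR] R. Barequet, G. Barequet, G. Rote, Formulae and growth rates of high-dimensional polycubes, *Combinatorica* 30 (2010).

[BCHS] C. Borgs, J. Chayes, R. van der Hofstad, G. Slade, Mean-field lattice trees, *Ann. Comb.* 3 (1999).

[BrK] D. Brydges, T. Kennedy, Mayer expansions and the Hamilton–Jacobi equation, *J. Stat. Phys.* 48 (1987).

[GaP] D. S. Gaunt, P. J. Peard, $1/d$-expansions for the free energy of weakly embedded site animal models of branched polymers, *J. Phys. A* 33 (2000).

[GeP] A. Georgakopoulos, C. Panagiotis, On the exponential growth rates of lattice animals and interfaces, *Combin. Probab. Comput.* 32 (2023); see also arXiv:2107.06272.

[Gra] B. T. Graham, Borel-type bounds for the self-avoiding walk connective constant, *J. Phys. A* 43 (2010).

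[Gri] G. Grimmett, *Percolation*, 2nd ed., Springer, 1999.

[HH] M. Heydenreich, R. van der Hofstad, *Progress in High-Dimensional Percolation and Random Graphs*, Springer, 2017.

[HM1] M. Heydenreich, K. Matzke, Critical site percolation in high dimension, *J. Stat. Phys.* 181 (2020); arXiv:1911.04159.

[HM2] M. Heydenreich, K. Matzke, Expansion for the critical point of site percolation: the first three terms, *Combin. Probab. Comput.* 31 (2022).

[HS] T. Hara, G. Slade, Mean-field critical behaviour for percolation in high dimensions, *Comm. Math. Phys.* 128 (1990).

[Ke] H. Kesten, Asymptotics in high dimensions for percolation, in *Disorder in Physical Systems*, Oxford University Press, 1990.

[Kl] D. A. Klarner, Cell growth problems, *Canad. J. Math.* 19 (1967).

[KS] N. Kawamoto, A. Sakai, Spread-out limit of the critical points for lattice trees and lattice animals in dimensions $d>8$, *Combin. Probab. Comput.* 33 (2024); arXiv:2205.09451.

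[MS] Y. Mejía Miranda, G. Slade, Expansion in high dimension for the growth constants of lattice trees and lattice animals, *Combin. Probab. Comput.* 22 (2013).

[PG] P. J. Peard, D. S. Gaunt, $1/d$-expansions for the free energy of lattice animal models of a self-interacting branched polymer, *J. Phys. A* 28 (1995).

[vHS] R. van der Hofstad, G. Slade, Asymptotic expansions in $n^{-1}$ for percolation critical values on the $n$-cube and $\mathbb Z^n$, *Random Structures Algorithms* 27 (2005).
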